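\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Universality at touching points of Angelesco ensembles]{Universality at the touching points of Angelesco ensembles at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Angelesco ensembles on any number of intervals, with external fields and an arbitrary positive definite matrix of non-negative repulsion exponents, near a point where the supports of two equilibrium measures touch. If the fields are analytic at that point, the equilibrium densities behave like $|x|^{2k\pm\theta}$, where $\theta$ varies continuously with the exponents. At each of these critical points we prove that the double scaling limit of the particles exists and is universal, with a polynomial rate. We also obtain a universal Mehler--Heine formula. The transition found by Deschout and Kuijlaars is the first critical point for one choice of the exponents. The proof uses no determinantal structure. It rests on a maximum principle for vector potentials and a monotone comparison with a model ensemble.
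\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}

An Angelesco system is a family of weights on intervals with disjoint interiors. Its multiple orthogonal polynomials are the average characteristic polynomials of a gas in which two particles repel with exponent $2$ if they share an interval, and with exponent $1$ otherwise \cite{Kui}. The macroscopic behavior is described by a vector equilibrium problem \cite{GR}.

When two intervals touch, one group of particles usually pushes the other away from the common endpoint. A phase transition occurs when the groups are in balance. Kaliaguine \cite{Kal} found the first example, where the limiting density behaves like $|x|^{-1/3}$. Mehler--Heine formulas at this point are due to Sorokin, Tulyakov and Takata, see the references in \cite{DK1}. Deschout and Kuijlaars described the transition in a double scaling limit, for the polynomials in \cite{DK1} and for the correlation kernel in \cite{DK2}. They treat two modified Jacobi weights without external field, by the steepest descent analysis of a $3\times3$ Riemann--Hilbert problem.

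For a single group of particles, universality is known to extend far beyond the determinantal case. It holds for general $\beta$ in the bulk and at a soft edge \cite{BFG,BEY1,BEY2,BH,Shc}, and for $\beta\ge1$ and a class of potentials at a hard edge \cite{RW}. For several groups on separated intervals there are precise macroscopic expansions \cite{BGG,BGK}. These results do not apply at a touching point. There the interaction between the groups is singular, and for general exponents no solvable ensemble is available whose limit could serve as a reference.

In this paper we construct the limits at a touching point and prove that they are universal. We allow all temperatures, any number of intervals, and critical points of every order.

\subsection{Angelesco ensembles with general interaction}

Let $d\ge2$, and let $K=(\beta_{ij})$ be a symmetric positive definite $d\times d$ matrix with $\beta_{ij}\ge0$ and $\beta_{12}>0$. We write $\beta_j=\beta_{jj}$. Let $\Delta_j=[a_j,b_j]$, $1\le j\le d$, be intervals with disjoint interiors such that $b_1=a_2=0$. Thus $\Delta_1\subset\Gamma_1:=(-\infty,0]$ and $\Delta_2\subset\Gamma_2:=[0,\infty)$.

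\begin{definition}
The Angelesco ensemble with interaction $K$ and weights $w_j$ has $n_j$ particles in $\Delta_j$, with joint density proportional to
\begin{equation}\label{ens}
\prod_{p<q}|x_p-x_q|^{\beta_{j(p)j(q)}}\prod_p w_{j(p)}(x_p).
\end{equation}
Here $x_p\in\Delta_{j(p)}$. We label the particles by non-zero integers, so that $\dots<x_{-2}<x_{-1}<0<x_1<x_2<\cdots$.
\end{definition}

The classical case is $\beta_j=2$ and $\beta_{ij}=1$ for $i\ne j$. We let a parameter $N$ tend to infinity and assume the following.
\begin{itemize}
\item[(A1)] The ratios $n_j/N$ have positive limits. The intervals may depend on $N$, and they converge to non-degenerate intervals.
\item[(A2)] The weights are
\[
w_j(x)=(x-a_j)^{\alpha_j^-}(b_j-x)^{\alpha_j^+}h_j(x)e^{-NV_{j,N}(x)},
\]
with fixed $\alpha_j^\pm>-1$. On a fixed compact interval containing all $\Delta_j$, the $h_j$ are fixed positive H\"older continuous functions, and the real functions $V_{j,N}$ are bounded in a H\"older norm and converge uniformly.
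\item[(A3)] $V_{1,N}$ and $V_{2,N}$ are analytic in a fixed disk around $0$ and converge uniformly there.
\end{itemize}
The exponents at the origin are denoted by $\alpha_1=\alpha_1^+$ and $\alpha_2=\alpha_2^-$.

For a signed measure $m$ we put
\[
G^m(z)=\int\log|z-y|\,dm(y),\qquad m(r)=m([-r,r]).
\]
For a vector $u$ of functions, $(Ku)_j=\sum_i\beta_{ji}u_i$. For a vector $m$ of measures, $G^m$ is the vector of their potentials.

\subsection{The phase transitions}

Let $I(\mu,\nu)=-\int G^\mu d\nu$. The equilibrium measures $\mu_N=(\mu_{j,N})$ minimize
\[
\frac12\sum_{i,j}\beta_{ij}I(\mu_i,\mu_j)+\sum_j\int V_{j,N}\,d\mu_j
\]
among positive measures of mass $n_j/N$ on $\Delta_j$. The minimizer exists and is unique \cite{BKMW}, and there are constants $l_{j,N}$ such that
\begin{equation}\label{EL}
(KG^{\mu_N})_j\le V_{j,N}+l_{j,N}\ \text{ on }\Delta_j,\quad\text{with equality on }\supp\mu_{j,N}.
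\end{equation}
Let $\mu$ be the minimizer for the limiting data.

\begin{definition}
The origin is a \emph{junction} if $\supp\mu_1\cup\supp\mu_2$ contains a neighborhood of $0$.
\end{definition}

Nothing is assumed about the supports away from $0$. Put
\[
\rho=\frac{\beta_{12}}{\sqrt{\beta_1\beta_2}}=\cos\pi\theta,\qquad 0<\theta<\frac12,\qquad
\Sigma=(\theta+\mathbb Z)\cup(-\theta+\mathbb Z),
\]
and for $\sigma\in\Sigma$ put
\[
e_1(\sigma)=-\frac{\cos\pi\sigma}{\rho\sqrt{\beta_1}}=\pm\frac1{\sqrt{\beta_1}},\qquad e_2(\sigma)=\frac1{\sqrt{\beta_2}}.
\]

\begin{proposition}\label{prop:exp}
Suppose that $0$ is a junction.
\begin{enumerate}
\item[(a)] There is $s\in\{1-\theta,\,1+\theta,\,3-\theta,\,3+\theta,\dots\}$ such that for small $r$
\[
\mu_j(r)=\sum_{\sigma\in\Sigma,\ \sigma\ge s}e_j(\sigma)\tau_\sigma r^\sigma,\qquad j=1,2,\qquad \tau_s>0.
\]
\item[(b)] For fixed small $0<r_1<r_2$ and large $N$ there are unique $\tau_{\sigma,N}$ with
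\[
\mu_{j,N}(r)=\sum_{\sigma\in\Sigma}e_j(\sigma)\tau_{\sigma,N}r^\sigma,\qquad r_1<r<r_2,\quad j=1,2.
\]
They tend to $\tau_\sigma$ if $\sigma\ge s$, and to $0$ otherwise.
\end{enumerate}
\end{proposition}

We call $s$ the \emph{order} of the junction. Exponents of the same kind are familiar from the $O(n)$ matrix model \cite{EK,KS}. The microscopic scale and the double scaling parameters are
\begin{equation}\label{scale}
\ell_N=(N\tau_{s,N})^{-1/s},\qquad
t_N=\bigl(N\tau_{\sigma,N}\,\ell_N^{\sigma}\bigr)_{\sigma\in\Sigma,\ 0<\sigma<s}.
\end{equation}
For a real vector $t=(t_\sigma)_{\sigma\in\Sigma,\,0<\sigma<s}$ we set $t_s=1$, and define signed measures $m_j^t$ on $\Gamma_j$ by
\begin{equation}\label{profile}
m_j^t(r)=\sum_{0<\sigma\le s}e_j(\sigma)t_\sigma r^\sigma,\qquad j=1,2.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Fix $\beta_1,\beta_2,\beta_{12},\alpha_1,\alpha_2$ and an order $s$. For every $t$ there is a random non-decreasing sequence $X^t=(X_p^t)_{p\ne0}$ with $X^t_{-1}<0<X^t_1$, whose law depends only on these data, such that the following hold.
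\begin{enumerate}
\item[(a)] Consider any ensemble that satisfies {\rm(A1)--(A3)} and has a junction of order $s$ at $0$. If $t_N\to t$, then $(x_p/\ell_N)_p$ converges to $X^t$ in finite dimensional distributions.
\item[(b)] If $t_N$ is only assumed bounded, there are $c,C>0$ such that
\[
\bigl|\PP(x_p\le\ell_Nu_p,\ p\in J)-\PP(X_p^{t_N}\le u_p,\ p\in J)\bigr|\le Cr^CN^{-c}
\]
whenever $1\le r\le\min(n_1,n_2)$, $J\subset\{p:0<|p|\le r\}$ and $|u_p|\le r$.
\item[(c)] The law of $X^t$ is continuous in $t$. Almost surely, for $j=1,2$,
\[
\#\{p: X_p^t\in\Gamma_j,\ |X_p^t|\le r\}=m_j^t(r)+O(\log^2r)\qquad\text{as }r\to\infty.
\]
In particular, different pairs $(s,t)$ give mutually singular laws.
\end{enumerate}
\end{theorem}

So for bounded $t_N$ the rescaled particles converge if and only if $t_N$ converges. Every $X^t$ occurs as a limit, see Section \ref{sec:model}.

Next consider $P_N(z)=\EE\prod_p(z-x_p)$. In the classical case this is the multiple orthogonal polynomial of type II \cite{Kui}. Define harmonic functions $\widehat H_1,\dots,\widehat H_d$ near $0$ by
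\begin{equation}\label{Hhat}
\widehat H_i=G^{\mu_{i,N}}\quad(i\ge3),\qquad (K\widehat H)_j=\re V_{j,N}+l_{j,N}\quad(j=1,2).
\end{equation}
Let $\mathcal H_N$ be the analytic function with $\mathcal H_N(0)=0$ whose real part is $\sum_j\widehat H_j$ up to a constant. In the classical case with $d=2$ it is $(V_{1,N}+V_{2,N})/3$ up to a constant.

\begin{theorem}\label{thm:MH}
There is an entire function $Q^t$, depending on the same data as $X^t$, such that in the situation of Theorem {\rm\ref{thm:main}(a)}
\begin{equation}\label{MH}
\lim_{N\to\infty}e^{-N\mathcal H_N(\ell_Nz)}\,\frac{P_N(\ell_Nz)}{P_N(0)}=Q^t(z),
\end{equation}
uniformly on compact subsets of $\mathbb C$.
\end{theorem}

If $s=1-\theta$, then $N\ell_N\to0$ and the exponential factor can be dropped. For two intervals without external field, the location and the scale of the transition are explicit.

\begin{theorem}\label{thm:JA}
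Assume {\rm(A1)} and {\rm(A2)} with $d=2$, $V_{j,N}=0$, $\Delta_1=[a,0]$ and $\Delta_2=[0,1]$. Define $\chi\in(0,\pi/2)$, $\mathfrak n>0$, $\varphi\in(0,\pi\theta)$ and $\psi$, all depending on $N$, by
\[
a=-\tan^2\chi,\qquad \mathfrak n e^{i\varphi}=\sqrt{\beta_2}\,n_2+e^{i\pi\theta}\sqrt{\beta_1}\,n_1,\qquad\psi=2\theta\chi-\varphi.
\]
Then Theorems {\rm\ref{thm:main}} and {\rm\ref{thm:MH}} hold with $s=1-\theta$, $\mathcal H_N=0$, and with \eqref{scale} replaced by
\[
\ell_N=4\sin^2\chi\left(\frac{\pi(1-\theta)}{\mathfrak n\sin2\chi}\right)^{\frac1{1-\theta}},\qquad
t_N=\frac{\mathfrak n\sin\psi}{\pi\theta}\left(\frac{\pi(1-\theta)}{\mathfrak n\sin2\chi}\right)^{\frac\theta{1-\theta}}.
\]
Thus the transition is at $a=-\tan^2(\varphi/2\theta)$, in a window of width $N^{-(1-2\theta)/(1-\theta)}$.
\end{theorem}

\begin{remark}
In the classical case $\theta=1/3$. Take $\alpha_1=\alpha_2$, $n_1=n_2=n$ and $a=-1+\sqrt2\,\tau n^{-1/2}$. Then
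\[
t_N\to t=-\Bigl(\frac{2}{\pi\sqrt6}\Bigr)^{1/2}\tau,\qquad \sqrt2\,n^{3/2}\ell_N\to c_0=\Bigl(\frac{4\pi}{3\sqrt6}\Bigr)^{3/2}.
\]
Hence $c_0X^t$ is the determinantal process with the Angelesco kernel of \cite{DK2}, and $Q^t(z/c_0)$ is the Mehler--Heine limit of \cite{DK1}, normalized to be $1$ at the origin. To our knowledge, the existence of the limits was not known for the higher orders $s=4/3,8/3,10/3,\dots$ in the classical case, nor for any order with general $K$.
\end{remark}

\begin{remark}
We do not obtain closed formulas for $X^t$ or $Q^t$ in general. We also do not treat unbounded $t_N$ or attractive interactions.
\end{remark}

\subsection{Overview of the rest of the paper}

Section \ref{sec:rig} shows that the potentials of the particles stay within $O(\log N)$ of the equilibrium potentials. We first show that a typical configuration is nearly a Fekete configuration, an idea used for planar Coulomb gases in \cite{Am,AR}. The passage from potentials to counting functions follows discrepancy theory \cite{AB}. The new ingredient is a maximum principle for several interacting groups.

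Section \ref{sec:eq} analyzes the equilibrium problem near $0$. As in \cite{CK,DK1}, we replace the equilibrium measures by signed measures without gaps.

Section \ref{sec:comp} is the core of the proof. We condition on all but the $2M$ central particles, as in \cite{BEY1}, where $M$ is a small power of $N$. A change of the lowest parameter $t_\theta$ moves the particles on both sides of $0$ in the same direction. Far from $0$, even a very small change outweighs the random fluctuations. The inequality of Holley and Preston therefore traps the conditional law between two model ensembles with nearly equal parameters. A change of variables in the spirit of \cite{BFG,Shc} shows that these two are close. Applied to the model itself, this argument shows that the models form a Cauchy sequence, which constructs the limit. Sections \ref{sec:p1}--\ref{sec:p3} complete the proofs.

Throughout, $c$ and $C$ are positive constants that may change from line to line, and $N$ and $M$ are large. We write $\nu_j$ for the counting measure of the particles in $\Delta_j$, and
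\[
G_\eta^m(z)=\int\log\max(|z-y|,\eta)\,dm(y).
\]
Thus $G_\eta^{\nu_j}$ is the potential obtained by spreading each particle over a circle of radius $\eta$.

\section{First tool: a maximum principle and rigidity}\label{sec:rig}

\subsection{The maximum principle}

\begin{lemma}\label{lem:max}
Let $u_1,\dots,u_d$ be continuous on the Riemann sphere with $u_j(\infty)=0$. Let $c_j\in\R$ and $D>0$.
\begin{enumerate}
\item[(a)] Let $d=2$. Suppose that each $u_j$ attains its maximum at a point where $(Ku)_j\le c_j+D$, and its minimum at a point where $(Ku)_j\ge c_j-D$. Then $|u_j|\le CD$, where $C$ depends only on $K$.
\item[(b)] Given $K$ and the intervals $\Delta_j$, there are $C,\delta_0>0$ with the following property. Let $u_j=G^{\xi_j^+}-G^{\xi_j^-}$, where $\xi_j^\pm$ are non-zero positive measures of equal mass, with continuous potentials, supported within distance $\delta_0$ of $\Delta_j$. If
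\begin{equation}\label{twosided}
(Ku)_j\le c_j+D\ \text{ on }\supp\xi_j^-,\qquad (Ku)_j\ge c_j-D\ \text{ on }\supp\xi_j^+
\end{equation}
for all $j$, then $|u_j|\le CD$ for all $j$.
\end{enumerate}
\end{lemma}

In (b), $u_j$ attains its maximum on $\supp\xi_j^-$ and its minimum on $\supp\xi_j^+$. So for $d=2$, part (a) applies under \eqref{twosided}, with no condition on the supports.

\begin{proof}
(a) Subtracting the two inequalities gives $\beta_1\osc u_1\le2D+\beta_{12}\osc u_2$, and the same holds with $1$ and $2$ exchanged. Now use $\beta_{12}^2<\beta_1\beta_2$.

(b) After multiplying $u_j$ by $\sqrt{\beta_j}$ we may assume $\beta_j=1$, so that $0\le\beta_{ij}<1$ for $i\ne j$. If the claim fails, there is a sequence of examples with $\max_j\sup|u_j|=1$, $D\to0$ and $\delta_0\to0$. The $c_j$ are bounded. We pass to a subsequence along which the $c_j$, the extreme values of $u_j$, and points of $\supp\xi_j^\mp$ where they are attained all converge, and $u_j\to u_j^\infty$ locally uniformly off $\Delta_j$.

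\emph{Step 1: $u^\infty=0$.} Put $v_j=(Ku)_j-c_j$ and $\hat v_j=\sgn(v_j)(|v_j|-D)_+$. These functions have finite Dirichlet integrals, and \eqref{twosided} gives $\hat v_j\Delta u_j\ge0$. Let $\phi$ be smooth, with support disjoint from $\Delta_i$ for all $i\ne j$. Then $v_j-u_j$ is eventually harmonic near $\supp\phi$. Hence $\int\nabla v_j\cdot\nabla(\phi^2\hat v_j)\le0$, that is,
\[
\int|\nabla(\phi\hat v_j)|^2\le\int\hat v_j^2\,|\nabla\phi|^2 .
\]
This inequality passes to the limit. Therefore $u^\infty$ is locally in $H^1$ off the finite set $E$ of endpoints of the intervals, and
\[
\int\nabla u_j^\infty\cdot\nabla(\phi^2v_j^\infty)\le0 .
\]
Since $u_j^\infty$ is harmonic off $\Delta_j$, this integral depends only on the values of $\phi$ near $\Delta_j$. So the inequality holds for every smooth $\phi$ on the sphere that vanishes near $E$. We sum over $j$ and use that $K$ is positive definite and $v^\infty$ is bounded. This gives $\int\phi^2|\nabla u^\infty|^2\le C\int|\nabla\phi|^2$. As $E$ has zero capacity, $u^\infty$ is constant, hence zero.

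\emph{Step 2: $u\to0$ uniformly.} Let $U_j^\pm(x)$ be the upper limit of $\pm u_j(z)$ along the sequence as $z\to x$. These functions are upper semicontinuous and non-negative, and they vanish off $\Delta_j$. We now write $c_j$ for the limit of $c_j$, and claim that
\begin{equation}\label{relaxed}
U_j^\pm(x)\le\Bigl(\pm c_j+\sum_{i\ne j}\beta_{ij}U_i^\mp(x)\Bigr)_+ .
\end{equation}
By symmetry we take the upper sign, and we may assume $U_j^+(x)>0$. Consider $u_j(z)-2h^{-2}\re(z-x)^2$ on the rectangle $|\re z-x|\le h$, $|\im z|\le h^2$, with $h$ small. It is negative on the vertical sides. By Step 1 it is at most $2h^2+o(1)$ on the horizontal sides. Along a subsequence its maximum is at least $U_j^+(x)-o(1)$, so the maximum is attained at a point of $\supp\xi_j^-$. At that point $u_j\ge U_j^+(x)-2h^2-o(1)$ and $v_j\le D$. Taking the limit and then $h\to0$ gives \eqref{relaxed}.

Let $c_*=\max_i|c_i|$. By symmetry assume that $c_*=c_j$. Let $x$ be the limit of the minimum points of $u_j$. At most one other interval $\Delta_i$ contains $x$; if none does, take any $i\neq j$. By \eqref{twosided} and \eqref{relaxed},
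\[
c_*+U_j^-(x)\le\beta_{ij}U_i^+(x)\le\beta_{ij}\bigl(c_*+\beta_{ij}U_j^-(x)\bigr).
\]
Thus $c_*=0$. Each point lies in at most two intervals, so applying \eqref{relaxed} twice now shows that all $U_j^\pm$ vanish. This contradicts $\max_j\sup|u_j|=1$.
\end{proof}

\subsection{Rigidity of the potentials}

We use the Remez inequality in the following form \cite[Appendix A4]{BE}. If $g(x)=\prod_i|x-y_i|^{\gamma_i}$ with $\gamma_i\ge0$ and $\sum\gamma_i\le n$, where $n\ge1$, then for every compact interval $I$
\begin{equation}\label{remez}
\bigl|\{x\in I: g(x)\ge e^{-1}\max\nolimits_Ig\}\bigr|\ge c\,|I|/n^2 .
\end{equation}

\begin{proposition}\label{prop:rig}
Let $B\ge1$. Consider an ensemble \eqref{ens} with at most $BN$ particles, on intervals in $[-N^B,N^B]$ of length at least $N^{-B}$. If $d>2$, let the intervals be as in {\rm(A1)}. Suppose that $w_j\,dx=e^{-\mathcal V_j}d\lambda_j$, where
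\begin{enumerate}
\item[(i)] $|\mathcal V_j(x)-\mathcal V_j(y)|\le1$ for $|x-y|\le N^{-B}$, and $\mathcal V_j$ is continuous;
\item[(ii)] $N^{-B}|E|^B\le\lambda_j(E)\le N^B|E|^{1/B}$ for Borel sets $E\subset\Delta_j$ with $|E|\le1$;
\item[(iii)] there are positive measures $m_j$ on $\Delta_j$ of mass $n_j\ge1$, with continuous potentials, and constants $l_j$, such that $(KG^m)_j-\mathcal V_j-l_j$ is at most $B\log N$ on $\Delta_j$ and at least $-B\log N$ on $\supp m_j$.
\end{enumerate}
Let $\eta=N^{-b}$, with $b$ fixed and sufficiently large. Then with probability at least $1-1/N$,
\[
|G_\eta^{\nu_j}(z)-G^{m_j}(z)|\le C\log N\qquad\text{for all $z\in\mathbb C$ and all $j$.}
\]
\end{proposition}

\begin{proof}
In this proof the particles within each interval are not ordered. For a particle $p$ in $\Delta_j$ put
\[
\Phi_p(x)=\sum_{q\ne p}\beta_{j\,j(q)}\log|x-x_q|-\mathcal V_j(x),\qquad x\in\Delta_j .
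\]
Apply \eqref{remez} on an interval of length $N^{-B}$ that contains a maximum point of $\Phi_p$. With (i) and (ii) this gives $\int e^{\Phi_p}d\lambda_j\ge N^{-C}e^{\max\Phi_p}$. So, given the other particles, the density of $x_p$ with respect to $\lambda_j$ is at most $N^Ce^{\Phi_p-\max\Phi_p}$. By (ii) and a union bound there is $C_1\ge B$ such that, with probability at least $1-1/N$,
\begin{equation}\label{fekete}
\Phi_p(x_p)\ge\max\Phi_p-C_1\log N,\qquad|x_p-x_q|\ge N^{-C_1}\qquad\text{for all }p\ne q .
\end{equation}
Assume \eqref{fekete} and $b\ge C_1+2$. We check \eqref{twosided} for $u_j=G_\eta^{\nu_j}-G^{m_j}$. Let $S_j$ be the maximum of $(KG_\eta^\nu)_j-\mathcal V_j$ on $\Delta_j$. By (iii),
\[
(Ku)_j\le S_j-l_j+B\log N\qquad\text{on }\supp m_j .
\]

Now let $x_p\in\Delta_j$. If the point where $S_j$ is attained lies within $\eta$ of a particle, move it by $2\eta$ inside $\Delta_j$. By the separation in \eqref{fekete} this changes the value by $O(1)$, and at the new point $G^\nu_\eta=G^\nu$. Hence
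\[
S_j\le\max\Phi_p+C\log N\le\Phi_p(x_p)+C\log N .
\]
For $|z-x_p|=\eta$ the separation then gives
\[
(KG_\eta^\nu)_j(z)=\Phi_p(x_p)+\mathcal V_j(x_p)+\beta_j\log\eta+O(1)\ge S_j+\mathcal V_j(x_p)-C\log N .
\]
On the other hand, $(KG^m)_j$ is the potential of a positive measure of mass $O(N)$. It is at most $\mathcal V_j(x_p)+l_j+C\log N$ on an interval $I\ni x_p$ of length $N^{-B}$. The Green function of $\mathbb C\setminus I$ is $O((\eta N^B)^{1/2})=O(1/N)$ at $z$, so the same bound holds at $z$. Therefore $(Ku)_j\ge S_j-l_j-C\log N$ on the circles around the particles in $\Delta_j$. Lemma \ref{lem:max} completes the proof.
\end{proof}

\subsection{Rigidity of the counting functions}

\begin{lemma}\label{lem:count}
Let $\nu$ be the counting measure of at most $BN$ real points. Let $m$ be a compactly supported signed measure on $\R$ with $|m|(I)\le B$ for all intervals of length $1/N$. Let $\eta\le N^{-2}$ and $8\le\varrho\le N^B$. If $|G_\eta^\nu-G^m-H|\le B\log N$ in $|z|<\varrho$ for some harmonic $H$, then
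\[
|\nu(r)-m(r)|\le C\log^2N\qquad\text{for }0\le r\le\varrho/8 .
\]
\end{lemma}

\begin{proof}
Bound the indicator of $[-r,r]$ from above and below by smooth functions that differ from it only within $1/N$ of $\pm r$. A dyadic partition of unity writes each of them as a sum of $O(\log N)$ bumps. Each bump $\phi$ lives on an interval of some length $h\ge1/N$ and satisfies $|\phi^{(k)}|\le Ch^{-k}$ for $k\le2$. Multiplying by a cutoff in $\im z$ on the scale $h$, we extend $\phi$ to a test function in the disk with $\int|\Delta\phi|\le C$. Green's formula then gives $\int\phi\,d(\nu-m)=O(\log N)+O(N\eta/h)=O(\log N)$. Now add up.
\end{proof}

\section{Second tool: the equilibrium problem near a junction}\label{sec:eq}

\subsection{A linear problem}

Pairs of functions or measures are extended by zero to vectors of length $d$. For $\sigma\in\Sigma$ define, with principal branches,
\[
f^\sigma(z)=\frac{\pi}{\sin\pi\sigma}\bigl(e_1(\sigma)\re z^\sigma,\ e_2(\sigma)\re(-z)^\sigma\bigr).
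\]
Then $f_j^\sigma$ is harmonic off $\Gamma_j$. Since $\cos^2\pi\sigma=\rho^2$, we have
\begin{equation}\label{modes}
(Kf^\sigma)_j=0\quad\text{on }\Gamma_j\setminus\{0\},\qquad j=1,2 .
\end{equation}
The flux of $\nabla f_j^\sigma$ through $|z|=r$ is $2\pi e_j(\sigma)r^\sigma$. In particular $f^t:=\sum_{0<\sigma\le s}t_\sigma f^\sigma$ satisfies $\Delta f_j^t=2\pi m_j^t$.

\begin{lemma}\label{lem:lin}
Let $f_1,f_2$ be real and continuous in an annulus centered at $0$, with $f_j(\bar z)=f_j(z)$. Suppose that $f_j$ is harmonic off $\Gamma_j$ and $(Kf)_j=0$ on $\Gamma_j$. Then $f=\sum_{\sigma\in\Sigma}\tau_\sigma f^\sigma$ with real $\tau_\sigma$. With $W_j=2\sqrt{\beta_j}\,\partial_zf_j$ we have, for $\im z>0$,
\begin{equation}\label{Y}
Y_\pm:=W_2+e^{\pm i\pi\theta}W_1=-2\pi i\sum_{\sigma\in\pm\theta+\mathbb Z}\sigma\tau_\sigma z^{\sigma-1}.
\end{equation}
\end{lemma}

\begin{proof}
By reflection, $W_1$ and $W_2$ continue analytically from above across the real axis. On $\Gamma_2$, $W_1$ is real and $W_2+\rho W_1$ is imaginary. On $\Gamma_1$, $W_2$ is real and $W_1+\rho W_2$ is imaginary. We have
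\begin{equation}\label{Y2}
\begin{aligned}
Y_\pm&=(W_2+\rho W_1)\pm i\sin(\pi\theta)\,W_1\\
&=e^{\pm i\pi\theta}\bigl((W_1+\rho W_2)\mp i\sin(\pi\theta)\,W_2\bigr).
\end{aligned}
\end{equation}
So $iz^{\mp\theta}Y_\pm$ is real on both half-axes, and is therefore a Laurent series with real coefficients. This defines $\tau_\sigma$ through \eqref{Y}. A direct computation shows that $f^\sigma$ contributes exactly the term $-2\pi i\sigma z^{\sigma-1}$ to one of $Y_\pm$ and nothing to the other. Hence $f-\sum\tau_\sigma f^\sigma$ is a constant vector. It is zero by \eqref{modes}, since $\beta_{12}^2\ne\beta_1\beta_2$.
\end{proof}

We shall use that a bound $C/|\im z|$ for an analytic function in an annulus implies a uniform bound in each smaller annulus $r_1\le|z|\le r_2$. To see this, multiply by $(z^2-r_3^2)(z^2-r_4^2)$, with $r_3<r_1$ and $r_4>r_2$, and apply the maximum principle.

\subsection{Proof of Proposition \ref{prop:exp}}

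We begin with two standard facts, see \cite{BKMW,ST}. First, \eqref{EL} holds quasi-everywhere. The inequality then holds everywhere because an interval is non-thin at each of its points, and the equality holds everywhere by upper semicontinuity. On $\supp\mu_{j,N}$ the upper semicontinuous terms of $(KG^{\mu_N})_j$ have a continuous sum, so each is continuous. By the continuity principle, $G^{\mu_{j,N}}$ is continuous in $\mathbb C$. Second, $\mu_N\to\mu$ weakly. Indeed the energy is lower semicontinuous, the minimizer is unique, and affine images of the $\mu_j$ with adjusted masses are competitors whose energies tend to that of $\mu$.

Put $f_N=G^{\mu_N}-\widehat H$, with $\widehat H$ from \eqref{Hhat}. Its components with index $i\ge3$ vanish. Near $0$ we have $\Delta f_{j,N}=2\pi\mu_{j,N}$ and
\begin{equation}\label{ELf}
(Kf_N)_j\le0\ \text{ on }\Gamma_j,\quad\text{with equality on }\supp\mu_{j,N},\qquad j=1,2.
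\end{equation}
Define $f$ in the same way from $\mu$. The functions $Y_\pm$ of $f_N$ and of $f$ are $O(1/|\im z|)$, uniformly in $N$.

Lemma \ref{lem:lin} applies to $f$ in a punctured disk. By the remark after the lemma and scaling, $Y_\pm=O(1/|z|)$. So only exponents $\sigma>0$ occur. Computing the flux through $|z|=r$ gives the expansion in (a), where $s$ is the smallest exponent that occurs. Positivity of $\mu_1$ and $\mu_2$ forces $\tau_s>0$ and $\cos\pi s=-\rho$. This proves (a).

Choose $r_0$ so small that the above holds in $|z|<r_0$ and both densities are positive for $0<|x|<r_0$. Let $I\subset\Gamma_j$ be a compact interval in this range. We claim that $I\subset\supp\mu_{j,N}$ for large $N$. By weak convergence, a gap in the support that meets $I$ has length $o(1)$. In such a gap, for fixed small $h$ and large $N$,
\[
\frac{d^2}{dx^2}(Kf_N)_j(x)\le-\beta_jh^{-2}\mu_{j,N}([x-h,x+h])+C\le-\frac ch+C<0 .
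\]
But $(Kf_N)_j$ vanishes at both ends of the gap. It would be positive inside, contrary to \eqref{ELf}.

So Lemma \ref{lem:lin} applies to $f_N$ in any fixed annulus with radii in $(0,r_0)$, and the flux gives the expansion in (b). The coefficients are unique because $z^\theta$ and $z^{-\theta}$ have different monodromy. The functions $Y_\pm$ of $f_N$ are locally bounded in the annulus and converge to those of $f$. Hence the coefficients converge, and
\begin{equation}\label{cauchy}
|\tau_{\sigma,N}|\le C(r_0/2)^{-\sigma}\qquad\text{for }\sigma>0 .
\end{equation}
This proves Proposition \ref{prop:exp}.\qed

\subsection{The modified potentials}

We now discard the negative powers. Put $f_N^+=\sum_{\sigma>0}\tau_{\sigma,N}f^\sigma$.

\begin{lemma}\label{lem:mod}
If $t_N$ is bounded, then $N|f_N-f_N^+|\le C\log N$ in a fixed disk around $0$.
\end{lemma}

\begin{proof}
Write $\Delta f_{j,N}^+=2\pi\widehat m_j$. For $0<\sigma<s$ we have $\tau_{\sigma,N}=O(\ell_N^{s-\sigma})$. Together with \eqref{cauchy} this shows that there is a fixed $r_1>0$ such that $\widehat m_j$ is positive on $C\ell_N\le|x|\le 2r_1$. Its negative part $\widehat m_j^-$ lives on $|x|\le C\ell_N$ and has density $O(N^{-1}\ell_N^{-\theta}|x|^{\theta-1})$. Let $\xi_j$ be $\widehat m_j^-$ minus the same mass spread uniformly over $\Gamma_j\cap\{r_1\le|x|\le2r_1\}$. Then $|G^{\xi_j}|\le CN^{-1}\log N$ on the sphere.

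Define $g=f_N-f_N^+$ for $|z|<2r_1$, and $g=\sum_{\sigma<0}\tau_{\sigma,N}f^\sigma$ for $|z|>r_1/2$. The definitions agree on the overlap, and $g$ is continuous on the sphere with $g(\infty)=0$. By \eqref{modes} and \eqref{ELf}, $(Kg)_j\le0$ on $\Gamma_j\cup\{\infty\}$, with equality on
\[
E_j=\supp\mu_{j,N}\cup\{x\in\Gamma_j:|x|\ge r_1\}\cup\{\infty\}.
\]
The function $u_j=g_j-G^{\xi_j}$ is harmonic off $\Gamma_j\cup\{\infty\}$ and superharmonic off $E_j$. It attains its maximum on the first set and its minimum on the second. So Lemma \ref{lem:max}(a) applies with $c_j=0$ and $D=CN^{-1}\log N$.
\end{proof}

\section{Comparison with a model ensemble}\label{sec:comp}

From now on we work on the microscopic scale. We fix $s$, let $t$ range over a compact set, and put
\[
\omega_j(x)=|x|^{\alpha_j}|x-z_0|^q,\qquad j=1,2,
\]
where $q\ge0$ is fixed and $z_0$ ranges over a bounded subset of $\mathbb C$. The second factor is needed only in Section \ref{sec:p2}. All constants are uniform in $t$ and $z_0$. We write $m^{\le L}$ and $m^{>L}$ for the restrictions of $m$ to $|x|\le L$ and to $|x|>L$.

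For $r\ge1$, let $\mathcal A_r$ be the class of events $\{x_p\le u_p\text{ for }p\in J\}$ with $J\subset\{p:0<|p|\le r\}$ and $|u_p|\le r$. Estimates for their probabilities are trivial unless the error term is small, and then the particles involved exist.

\subsection{Controlled ensembles}

The following definition collects all that we need to know about an ensemble.

\begin{definition}\label{def:ctrl}
Fix $B\ge2$ and $0<\delta<1/s$, and put $\varrho=N^\delta$. An ensemble \eqref{ens} with at most $BN$ particles is \emph{$(N,t)$-controlled} if $[-\varrho,\varrho]\subset\Delta_1\cup\Delta_2$ and there are $\eta\in[N^{-B},N^{-2}]$ and harmonic functions $H_1,\dots,H_d$ in $|z|<\varrho$ such that
\begin{itemize}
\item[(C1)] for $j=1,2$ we have $w_j=\omega_j\exp(-(KH)_j+E_j)$ on $\Gamma_j\cap(-\varrho,\varrho)$, with $\osc E_j\le N^{-\delta}$;
\item[(C2)] with probability at least $1-1/N$, $|G_\eta^{\nu_j}-f_j^t-H_j|\le B\log N$ in $|z|<\varrho$ for all $j$.
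\end{itemize}
\end{definition}

\begin{lemma}\label{lem:isctrl}
In the situation of Theorem {\rm\ref{thm:main}(b)}, the particles $x_p/\ell_N$ form an $(N,t_N)$-controlled ensemble, with $B$ and $\delta$ independent of $N$. The same holds if all weights are first multiplied by $|x-\ell_Nz_0|^q$.
\end{lemma}

\begin{proof}
Take $H_j(z)=N\widehat H_j(\ell_Nz)-n_j\log\ell_N$. For small $\delta$, (C1) follows from \eqref{Hhat} and the H\"older continuity of $h_j$. By \eqref{scale} and \eqref{cauchy},
\[
Nf_N^+(\ell_Nz)=f^{t_N}(z)+O(|z|^s|\ell_Nz|^c),
\]
and the error is bounded for $|z|<N^\delta$ if $\delta$ is small. Now (C2) follows from Lemma \ref{lem:mod} and Proposition \ref{prop:rig}, applied with $\mathcal V_j=NV_{j,N}$ and $m=N\mu_N$.
\end{proof}

\begin{lemma}\label{lem:far}
On the event in {\rm(C2)} we have
\begin{equation}\label{disc}
|\nu_j(r)-m_j^t(r)|\le C\log^2N\qquad\text{for }r\le\varrho/8 .
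\end{equation}
Moreover, for $2\le L\le\varrho/8$ the functions
\[
F_j^L=G^{\nu_j^{>L}}+G^{(m_j^t)^{\le L}}-f_j^t-H_j,\qquad 1\le j\le d,
\]
are harmonic in $|z|<L$, and $|\nabla F_j^L|\le CL^{-1}\log^3N$ for $|z|\le L/4$.
\end{lemma}

\begin{proof}
The difference $f_j^t-G^{(m_j^t)^{\le L}}$ is harmonic in $|z|<L$, for every $L$. So $F_j^L$ is harmonic, and \eqref{disc} follows from Lemma \ref{lem:count}. For $|z|\le L/2$,
\[
F_j^L=(G_\eta^{\nu_j}-f_j^t-H_j)-G_\eta^{(\nu_j-m_j^t)^{\le L}}+O(1).
\]
The kernel $y\mapsto\log\max(|z-y|,\eta)$ has supremum norm and total variation $O(\log N)$ on $[-L,L]$. Integration by parts and \eqref{disc} give $F_j^L=O(\log^3N)$. The gradient bound follows.
\end{proof}

\subsection{The model ensemble}\label{sec:model}

Fix $r_*$ so large that the term $r^s$ dominates in \eqref{profile} and in its derivative for $r\ge r_*$. For a large integer $M$ define $R_j>r_*$ by $m_j^t(R_j)=M$. Then $R_j$ is of order $M^{1/s}$. Put $\overline m_j^{\,t}=(m_j^t)^{\le R_j}$.

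\begin{definition}
The model ensemble $\PP_M^t$ has $M$ particles in each of $[-R_1,0]$ and $[0,R_2]$, interaction $(\beta_{ij})_{i,j\le2}$, and weights $\omega_j\exp\bigl(-(KG^{\overline m^{\,t}})_j\bigr)$.
\end{definition}

If the mass of $\overline m_j^{\,t}$ in $[-r_*,r_*]$ is spread uniformly over $\Gamma_j\cap[-r_*,r_*]$, the measure becomes positive and its potential changes by $O(1)$. The potentials are H\"older continuous, with constants polynomial in $M$. So Proposition \ref{prop:rig} applies with $N=M$. It shows that $\PP_M^t$ is $(M,t)$-controlled, with $H=G^{\overline m^{\,t}}-f^t$ and $E_j=0$. The estimate of that proposition holds in the whole plane. Lemma \ref{lem:count} therefore gives, with probability at least $1-1/M$,
\begin{equation}\label{discM}
|\nu_j(r)-\overline m_j^{\,t}(r)|\le C\log^2M\qquad\text{for all }r\ge0,\ j=1,2 .
\end{equation}

\subsection{First comparison: a change of variables}

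\begin{lemma}\label{lem:transport}
For $A\in\mathcal A_r$ and $\varepsilon=|t-t'|$ we have
\[
|\PP_M^t(A)-\PP_M^{t'}(A)|\le Cr^C(\varepsilon\log^5M+M^{-1}).
\]
\end{lemma}

\begin{proof}
We may assume that $r$ exceeds a large constant and that the right-hand side is small. In particular $3r<R_j$.

For large $|x|$, $x\in\Gamma_j$, define $\widetilde T(x)=xw$ by $m_j^{t'}(|x|w)=m_j^t(|x|)$. After division by $|x|^s$, this equation is analytic in $w$, $t$, $t'$ and the small quantities $|x|^{\sigma-s}$. By the implicit function theorem, $w$ is an analytic function of the other variables, and $w=1$ when $t=t'$. Let $\phi$ be smooth, with $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$. Put
\[
T(x)=x+\zeta(x),\qquad \zeta(x)=\phi(|x|/r)(\widetilde T(x)-x).
\]
Then
\begin{equation}\label{zeta}
|\zeta^{(k)}(x)|\le C\varepsilon(1+|x|)^{1-k},\qquad0\le k\le3 .
\end{equation}
So $T$ is increasing, is the identity on $[-r,r]$, and maps the intervals of $\PP_M^t$ onto those of $\PP_M^{t'}$. Let $\PP'$ be the pull-back of $\PP_M^{t'}$ under $T$. Then $\PP'(A)=\PP_M^{t'}(A)$.

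The measure $\gamma_j=T_*\overline m_j^{\,t}-\overline m_j^{\,t'}$ has mass zero, support in $[-3r,3r]$, and density $O(\varepsilon r^s|x|^{\theta-1})$. The derivative of $G^{\gamma_j}$ on $\R$ is a multiple of the Hilbert transform of this density. We use the theorem of M.~Riesz in $L^p$, $1<p<1/(1-\theta)$, on $[-6r,6r]$, and the decay like $x^{-2}$ outside. It follows that $G^{\gamma_j}$ has total variation $O(\varepsilon r^C)$ on $\R$.

Put $k(x,y)=\log\frac{T(x)-T(y)}{x-y}$ and $\xi_j=\nu_j-\overline m_j^{\,t}$. Substituting in \eqref{ens} and completing the square, we find that $\log(d\PP'/d\PP_M^t)$ equals a constant plus
\begin{equation}\label{Lambda}
\frac12\sum_{i,j}\beta_{ij}\iint k\,d\xi_i\,d\xi_j+\sum_j\int\Psi_j\,d\xi_j,
\end{equation}
where
\[
\Psi_j=\Bigl(1-\frac{\beta_j}2\Bigr)\log T'+\log\frac{\omega_j\circ T}{\omega_j}+(KG^\gamma)_j\circ T .
\]
By \eqref{zeta}, $\Psi_j$ has total variation $O(\varepsilon(\log M+r^C))$ on the $j$th interval. We also have
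\[
|\partial_x\partial_yk(x,y)|\le C\varepsilon(1+|x|+|y|)^{-2}.
\]
For $|x-y|\le(1+|x|)/2$ this follows from \eqref{zeta} and $e^k=1+\int_0^1\zeta'(x+u(y-x))\,du$. In the remaining case it follows from
\[
\partial_x\partial_yk=\frac{T'(x)T'(y)}{(T(x)-T(y))^2}-\frac1{(x-y)^2}=\frac{O(\varepsilon)}{(x-y)^2}.
\]

Each $\xi_j$ has mass zero. Integration by parts thus shows that \eqref{Lambda} is $O(\varepsilon r^C\log^5M)$ on the event \eqref{discM}. After enlarging its constant, this event has probability at least $1-1/M$ under both $\PP_M^t$ and $\PP'$, since $|\gamma_j|(\R)\le1$. This bounds the total variation distance between $\PP^t_M$ and $\PP'$, and the lemma follows.
\end{proof}

\subsection{Second comparison: monotonicity}

We recall the Holley--Preston inequality \cite{Pre}, see also \cite{KR}. Let $g,g'$ be probability densities on $\R^n$ with
\begin{equation}\label{holley}
g(x\wedge y)\,g'(x\vee y)\ge g(x)\,g'(y)\qquad\text{for all }x,y,
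\end{equation}
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. Then $\int_Ag\ge\int_Ag'$ for every decreasing set $A$.

Consider two ensembles of ordered particles $x_{-M}<\dots<x_M$ with the same interaction. Let their weights be $\omega_je^{\Phi_j}$ on $I\cap\Gamma_j$ and $\omega_je^{\Phi_j^*}$ on $I^*\cap\Gamma_j$, where $I$ and $I^*$ are intervals around $0$. Their densities satisfy \eqref{holley} provided that
\begin{itemize}
\item[(H)] each endpoint of $I$ lies weakly to the left of the corresponding endpoint of $I^*$, and $\Phi_j^*-\Phi_j$ is non-decreasing on $I\cap I^*\cap\Gamma_j$.
\end{itemize}
Indeed, \eqref{holley} can be checked factor by factor. For the one-particle factors it follows from (H). For the factors $(x_q-x_p)_+^{\beta}$ it holds because they are log-concave functions of $x_q-x_p$.

\begin{proposition}\label{prop:comp}
Let $\PP$ be $(N,t)$-controlled, let $\kappa=\delta/11$, and let $N^{\kappa/3}\le M\le N^\kappa$. Then
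\[
|\PP(A)-\PP_M^t(A)|\le Cr^CM^{-c}\qquad\text{for }A\in\mathcal A_r .
\]
\end{proposition}

\begin{proof}
Put $\varepsilon=M^{-\theta/(2s)}$ and $L=M^{10}$. Let $t^\pm$ be $t$ with $t_\theta$ replaced by $t_\theta\pm\varepsilon$. By Lemma \ref{lem:transport} it suffices to prove
\begin{equation}\label{sandwich}
\PP_M^{t^-}(A)-C/M\le\PP(A)\le\PP_M^{t^+}(A)+C/M .
\end{equation}
We prove the first inequality. The proof of the second is the same with all comparisons reversed.

We condition on the particles $x_p$ with $|p|>M$. Outside a set of probability $1/N$, they belong to some configuration in the event (C2). Then the conclusions of Lemma \ref{lem:far} that involve only these particles hold.

\emph{Step 1: the conditional law.} The particles with $|p|\le M$ form an ensemble on $I=(x_{-M-1},x_{M+1})$. By \eqref{disc} and $s>1/2$ we have $|I|\le CM^2$. Let $\pi_j$ count the conditioned particles in $\Gamma_j\cap[-L,L]$, so that $\pi_j(y)=(\nu_j(y)-M)_+$ for $y\le L$. By (C1) and \eqref{modes}, the conditional weights are
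\[
\omega_j\exp\bigl(\Phi_j+(KF^L)_j+E_j\bigr),\qquad\Phi_j=\bigl(KG^{\pi-(m^t)^{\le L}}\bigr)_j .
\]
The oscillation of $(KF^L)_j+E_j$ on $I\cap\Gamma_j$ is $O(M^{-3})$. So is that of $C_2L^{-1/2}x$, for any constant $C_2$. There are $2M$ particles. Up to an error $O(M^{-2})$ in total variation, we may therefore take the weights to be
\begin{equation}\label{condw}
\omega_j\exp\bigl(\Phi_j(x)-C_2L^{-1/2}x\bigr).
\end{equation}

\emph{Step 2: the outer charges are ordered.} Let $I^*=(-R_1,R_2)$ be the domain of $\PP_M^{t^-}$, and let $\pi_j^*$ be the restriction of $m_j^{t^-}$ to $R_j<|x|\le L$. Since $e_1(\theta)<0<e_2(\theta)$,
\[
m_1^{t^-}(y)=m_1^t(y)+\varepsilon\beta_1^{-1/2}y^\theta,\qquad m_2^{t^-}(y)=m_2^t(y)-\varepsilon\beta_2^{-1/2}y^\theta .
\]
For small $c$, both $\pi_j(y)$ and $\pi_j^*(y)$ vanish when $y\le cM^{1/s}$. For larger $y$ we have $\varepsilon y^\theta\ge cM^{\theta/(2s)}$, which is much larger than $\log^2N$. So \eqref{disc} gives
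\begin{equation}\label{order}
\pi_1(y)\le\pi_1^*(y),\qquad\pi_2(y)\ge\pi_2^*(y)\qquad\text{for }0\le y\le L,
\end{equation}
as well as $x_{-M-1}\le-R_1$ and $x_{M+1}\le R_2$. Moreover $|\pi_j(L)-\pi_j^*(L)|\le CL^\theta$.

\emph{Step 3: the forces are ordered.} The weights of $\PP_M^{t^-}$ are $\omega_je^{\Phi_j^*}$, where
\[
\Phi_j^*-\Phi_j=(KG^{\pi^*-\pi})_j+\varepsilon\bigl(KG^{\lambda^{\le L}}\bigr)_j,\qquad \lambda=\frac1{2\pi}\Delta f^\theta .
\]
By \eqref{modes} we may replace $G^{\lambda^{\le L}}$ by $G^{\lambda^{\le L}}-f^\theta$ on $\Gamma_j$. This difference is harmonic in $|z|<L$, and by homogeneity its gradient is $O(L^{\theta-1})$ for $|z|\le L/2$. For $x\in I\cap I^*$, integration by parts gives
\begin{align*}
\frac d{dx}G^{\pi_1^*-\pi_1}(x)&=\int_0^L\frac{\pi_1^*(y)-\pi_1(y)}{(y+x)^2}\,dy+O(L^{\theta-1}),\\
\frac d{dx}G^{\pi_2^*-\pi_2}(x)&=\int_0^L\frac{\pi_2(y)-\pi_2^*(y)}{(y-x)^2}\,dy+O(L^{\theta-1}).
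\end{align*}
The numerators vanish near the poles, and they are non-negative by \eqref{order}. Since $\theta<1/2$, the derivative of $\Phi_j^*-\Phi_j$ is at least $-C_2L^{-1/2}$ for a suitable $C_2$.

Thus (H) holds for the weights \eqref{condw} and those of $\PP_M^{t^-}$. The event $A$ is decreasing, so its conditional probability is at least $\PP_M^{t^-}(A)-CM^{-2}$. Averaging gives the first inequality in \eqref{sandwich}.
\end{proof}

\subsection{Conclusion of the comparison}

\begin{proposition}\label{prop:concl}
For $A\in\mathcal A_r$ the limit $\PP_\infty^t(A)=\lim_{M\to\infty}\PP_M^t(A)$ exists. If $\PP$ is $(N,t)$-controlled, then
\begin{equation}\label{rate}
|\PP(A)-\PP_\infty^t(A)|\le Cr^CN^{-c}.
\end{equation}
Moreover, for $\Lambda\ge2$, with $\PP$-probability at least $1-C/\Lambda-1/N$,
\begin{equation}\label{unif}
|\nu_j(r)-m_j^t(r)|\le C\log^2r\qquad\text{for }\Lambda\le r\le\varrho/8,\ j=1,2 .
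\end{equation}
\end{proposition}

\begin{proof}
The model ensembles are controlled. If $N\le N'\le N^2$, Proposition \ref{prop:comp} applies to both $\PP_N^t$ and $\PP_{N'}^t$ with $M=\lfloor N^\kappa\rfloor$. Hence $|\PP_N^t(A)-\PP_{N'}^t(A)|\le Cr^CN^{-c}$. Summing along $N,N^2,N^4,\dots$ gives the limit, and \eqref{rate} for the model. One more application of Proposition \ref{prop:comp} gives \eqref{rate} in general.

For $1\le k\le Cr^s$, either $\{\nu_j(r)\ge k\}$ or its complement belongs to $\mathcal A_{Cr^{s+1}}$, up to a null set. Compare $\PP$ with $\PP_M^t$ through \eqref{rate}, where $M$ is a large fixed power of $r$, and use \eqref{discM}. For some $c'>0$ this gives
\begin{equation}\label{onepoint}
\PP\bigl(|\nu_j(r)-m_j^t(r)|>C\log^2r\bigr)\le Cr^{-s-2}\qquad\text{for }2\le r\le N^{c'} .
\end{equation}
Sum \eqref{onepoint} over those $r$ for which $m_j^t(r)$ is an integer. There are $O(R^s)$ of them in $[R,2R]$, and the other values of $r$ follow by monotonicity. This proves \eqref{unif} for $r\le N^{c'}/2$. For larger $r$ it follows from \eqref{disc}.
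\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:p1}

Take $q=0$. By \eqref{unif}, each $x_p$ is tight under $\PP_M^t$ as $M\to\infty$. By \eqref{rate}, the joint distribution functions converge locally uniformly, so their limits are continuous. They define the law of a non-decreasing sequence $X^t$ whose coordinates have no atoms. In particular $X^t_{-1}<0<X^t_1$. The model involves only $\beta_1,\beta_2,\beta_{12},\alpha_1,\alpha_2,s$ and $t$, and the same is then true of $X^t$.

Part (b) is \eqref{rate} together with Lemma \ref{lem:isctrl}. Lemma \ref{lem:transport} and \eqref{rate}, with $M=\lfloor|t-t'|^{-1}\rfloor$, give
\[
|\PP_\infty^t(A)-\PP_\infty^{t'}(A)|\le Cr^C|t-t'|^c,\qquad A\in\mathcal A_r .
\]
This proves the continuity in $t$, and (a) follows from (b).

Finally, \eqref{onepoint} passes to $X^t$ for every $r\ge2$. The Borel--Cantelli lemma, applied to the radii where $m_j^t(r)$ is an integer, gives the counting estimate in (c). All exponents in \eqref{profile} are positive, so $s$ and $t$ can almost surely be read off from $X^t$. This gives the mutual singularity.\qed

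\section{Proof of Theorem \ref{thm:MH}}\label{sec:p2}

We keep the microscopic variables, so that $x_p$ stands for $x_p/\ell_N$. Put
\[
Z_N(z)=e^{-N\mathcal H_N(\ell_Nz)}\prod_p\Bigl(1-\frac z{x_p}\Bigr).
\]
The expression under the limit in \eqref{MH} is $\widetilde\EE Z_N(z)$, where $\widetilde\PP$ is the ensemble with weights $|x|w_j$. This ensemble satisfies our assumptions with $\alpha_j+1$ in place of $\alpha_j$, and it has the same $\ell_N$ and $t_N$. Fix a disk $|z|\le R$ with $R\ge1$.

\emph{Convergence in law.} For $\Lambda\ge4R$ let $\Pi_\Lambda^t$ be the analytic function in $|z|<\Lambda$ that vanishes at $0$ and has real part $\sum_j(f_j^t-G^{(m_j^t)^{\le\Lambda}})$ up to a constant. Put
\[
Z_{N,\Lambda}(z)=e^{\Pi_\Lambda^{t_N}(z)}\prod_{|x_p|\le\Lambda}\Bigl(1-\frac z{x_p}\Bigr).
\]
Let $L=\varrho/8$. Since $\re N\mathcal H_N(\ell_Nz)=\sum_jH_j(z)$ up to a constant,
\[
\log\Bigl|\frac{Z_N(z)}{Z_{N,\Lambda}(z)}\Bigr|=\sum_j\Bigl(F_j^L(z)+\int_{\Lambda<|y|\le L}\log|z-y|\,d(\nu_j-m_j^{t_N})(y)\Bigr)+\text{const}.
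\]
The quotient equals $1$ at $z=0$. We estimate the gradient of the right-hand side by Lemma \ref{lem:far}, and by \eqref{unif} after an integration by parts. With probability at least $1-C/\Lambda-2/N$ we obtain
\begin{equation}\label{tail}
\sup_{|z|\le R}\Bigl|\log\frac{Z_N(z)}{Z_{N,\Lambda}(z)}\Bigr|\le C\Bigl(\frac{\log^2\Lambda}\Lambda+\frac{\log^3N}L\Bigr).
\end{equation}
For fixed $\Lambda$, Theorem \ref{thm:main} shows that $Z_{N,\Lambda}$ converges in law to the same expression formed with $t$ and with the limit process for the exponents $\alpha_j+1$. By Theorem \ref{thm:main}(c) and the same integration by parts, this expression converges almost surely as $\Lambda\to\infty$ to a random entire function $Z^t$. Hence $Z_N\to Z^t$ in law under $\widetilde\PP$.

\emph{Uniform integrability.} Choose $1<q<2+\min(\alpha_1,\alpha_2)$ and let $|z_0|=R$. Let $\PP_{z_0}$ have density proportional to $|Z_N(z_0)|^q$ with respect to $\widetilde\PP$. By Lemma \ref{lem:isctrl} it is controlled, with
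\[
\omega_j(x)=|x|^{\alpha_j+1-q}|x-z_0|^q,
\]
uniformly in $z_0$. So \eqref{unif} and \eqref{tail} hold for $\PP_{z_0}$. For a large fixed $\Lambda$, with probability at least $3/4$ the quotient $Z_N/Z_{N,\Lambda}$ and the number of particles in $[-\Lambda,\Lambda]$ are bounded. Comparing with a model of large fixed size through \eqref{rate}, we also find $c>0$ such that $|x_{\pm1}|\ge c$ with probability at least $3/4$. Thus $\PP_{z_0}(|Z_N(z_0)|\le C)\ge1/2$, and
\[
\widetilde\EE|Z_N(z_0)|^q=\bigl(\EE_{z_0}|Z_N(z_0)|^{-q}\bigr)^{-1}\le2C^q .
\]
By subharmonicity this bound extends to $|z_0|\le R$. Therefore $\widetilde\EE Z_N(z)\to Q^t(z):=\EE Z^t(z)$ pointwise and boundedly in the disk. Since $R$ is arbitrary, Vitali's theorem completes the proof.\qed

\section{Proof of Theorem \ref{thm:JA}}\label{sec:p3}

Sections \ref{sec:p1} and \ref{sec:p2} use the equilibrium problem only through Lemma \ref{lem:isctrl}. It is thus enough to prove that lemma for the present $\ell_N$ and $t_N$, with constant $H_j$. We do so by constructing signed equilibrium measures explicitly. Boundedness of $t_N$ implies that $\psi\to0$. Then $\chi$ stays in a compact subset of $(0,\pi/2)$, and $\psi=O(\ell_N^{1-2\theta})$.

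The function $w=\sqrt{(z-1)/(z-a)}$ maps the complement of $[a,1]$ in the sphere onto the right half-plane. Its boundary values are $\pm iy$, where $y=\sqrt{(1-x)/(x-a)}$, and $y_0:=y(0)=\cot\chi$. The function $(y_0+iw)/(y_0-iw)$ maps the right half-plane onto the upper half-plane, and sends $1$ to $e^{2i\chi}$. Put
\[
Y_+(z)=\Bigl(\frac{y_0+iw}{y_0-iw}\Bigr)^{\theta}\frac{2\mathfrak n}{1-w^2}\Bigl(\cos\psi+\sin\psi\,\frac{1-iy_0w}{y_0+iw}\Bigr)\frac{dw}{dz},\qquad Y_-(z)=\overline{Y_+(\bar z)},
\]
and define $W_1,W_2$ by $W_2+e^{\pm i\pi\theta}W_1=Y_\pm$.

As $z\to\infty$ we have $Y_+\sim\mathfrak ne^{i(2\theta\chi-\psi)}/z=\mathfrak ne^{i\varphi}/z$, so $W_j\sim\sqrt{\beta_j}\,n_j/z$. Both boundary values of $Y_\pm$ lie in $i\R$ on $(0,1)$, and in $ie^{\pm i\pi\theta}\R$ on $(a,0)$. The singularities at $a$, $0$ and $1$ are of order less than one. By \eqref{Y2}, $W_j$ is therefore analytic off $\Delta_j$, and
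\[
W_j(z)=\sqrt{\beta_j}\int\frac{dm_j(x)}{z-x}
\]
for a real signed measure $m_j$ on $\Delta_j$ of mass $n_j$. Also by \eqref{Y2}, $(KG^m)_j$ is constant on $\Delta_j$. With $v=(y_0-y)/(y_0+y)$, the jump of $W_j$ gives
\begin{equation}\label{density}
\frac{dm_j}{dx}=\frac{\mathfrak n\,|y'(x)|}{\pi\sqrt{\beta_j}\,(1+y^2)}\sum_\pm|v|^{\pm\theta}\Bigl(\cos\psi+\sin\psi\,\frac{1\pm y_0y}{y_0\mp y}\Bigr).
\end{equation}

By Lemma \ref{lem:lin}, $G^m$ equals a constant vector plus $\sum_{\sigma>0}\tau_\sigma f^\sigma$ near $0$. As in \eqref{cauchy}, $|\tau_\sigma|\le CNr_0^{-\sigma}$ for a fixed $r_0>0$. Put $k=1/(4\sin^2\chi)$. As $x\to0$ we have $v\sim kx$ and $|y'|\to2ky_0$. So \eqref{density} gives
\[
\tau_\theta=\frac{\mathfrak n\,k^\theta\sin\psi}{\pi\theta},\qquad
\tau_{1-\theta}=\frac{\mathfrak n\,k^{1-\theta}\sin2\chi}{\pi(1-\theta)}\,(1+O(\psi)).
\]
Hence $\tau_\theta\ell_N^\theta=t_N$ and $\tau_{1-\theta}\ell_N^{1-\theta}=1+O(N^{-c})$. For small $\delta$ it follows that $G^m(\ell_Nz)-f^{t_N}(z)$ is constant up to $O(1)$ in $|z|<N^\delta$.

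In the sum in \eqref{density}, the term with the lower sign is at least $|v|^{-\theta}/2$, and the other term is at least $-C|\psi||v|^{\theta-1}$. Since $|v|\ge c|x|$, the measure $m_j$ is positive for $|x|\ge C\ell_N$, and $m_j(C\ell_N)>0$ if $C$ is large. Spreading this mass uniformly over $\Gamma_j\cap[-C\ell_N,C\ell_N]$ makes $m_j$ positive and changes its potential by $O(1)$. Proposition \ref{prop:rig} now applies with $\mathcal V_j=0$ and gives (C2) with constant $H_j$. Condition (C1) follows from the H\"older continuity of $h_j$, as before. This completes the proof.\qed

\end{document}
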